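# Bounded-energy compactness for the Yamabe and Escobar problems: analytic metrics in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For smooth metrics, compactness of the set of solutions fails from dimension 25 for the Yamabe problem, and from dimension 15 for Escobar's scalar-flat problem. We prove that for real-analytic metrics there is no critical dimension at bounded energy. In every dimension, the solutions of either problem with bounded energy, or with bounded Morse index, form a compact set, unless the manifold is conformally the sphere or the ball. The same holds for smooth metrics definable in an o-minimal structure, and for every member of a generic finite-dimensional family of smooth metrics.

## 1. Introduction

Let $(M^n,g)$ be a smooth compact connected Riemannian manifold. We treat two problems together:

* **(C)** $M$ is closed, $N=M$, and $p=\frac{n+2}{n-2}$;
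* **(B)** $N=\partial M\neq\emptyset$, and $p=\frac n{n-2}$.

With $h_g$ the mean curvature of the boundary, put
$$\langle u,v\rangle=\int_M\Big(g(du,dv)+\tfrac{n-2}{4(n-1)}R_guv\Big)+\tfrac{n-2}2\int_{\partial M}h_guv .$$
We assume that $g$ has *positive type*, meaning that this form is positive definite on $H^1(M)$. We write $\|\cdot\|$ for its norm. A *solution* is a smooth $u>0$ with
$$\langle u,v\rangle=\int_Nu^pv\qquad\text{for all }v\in H^1(M).$$
In case (C) the metric $u^{4/(n-2)}g$ has constant scalar curvature. In case (B) it is scalar-flat with constant boundary mean curvature. Solutions are critical points of the energy
$$E(u)=\tfrac12\|u\|^2-\tfrac1{p+1}\int_N|u|^{p+1}.$$
The energy of a solution is a fixed multiple of the volume of $N$ in the new metric. Its Morse index is denoted by $\operatorname{ind}(u)$.

### Previous results

Exclude the conformal classes of the round sphere and the Euclidean ball. Schoen asked whether the set of solutions is compact in case (C), and the same question has been studied in case (B).

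In case (C), compactness holds for $n\le24$ (Khuri–Marques–Schoen [KMS]). It fails for $n\ge25$ (Brendle [B3], Brendle–Marques [BM]). Gong–Li [GL] constructed examples with unbounded volume.

In case (B), Almaraz [A1] proved compactness for $n\ge7$ when the boundary has no umbilic points. He gave counterexamples for $n\ge25$ in [A2]. Low dimensions were treated in [AQW, KMW]. Gong–Kim–Musso–Wei [G1, G2] recently found the sharp range: $n\le14$ in general, and $n\le21$ for umbilic boundary.

Above the critical dimensions, the compactness theorems known to me require local conformal flatness [Sc, FO], or pointwise nonvanishing of a conformal curvature quantity [A1, GM, LZ, M1].

The counterexamples of [A2, B3, BM] have bounded energy. Their metrics are built from infinitely many perturbations accumulating at a point. We show that infinite complexity of this kind is unavoidable.

### New results

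Let $\mathcal W$ be the Weyl tensor in case (C), and the trace-free second fundamental form in case (B). Fix an o-minimal expansion $\mathcal S$ of the real field [DM]. For $x\in N$ we say:

* $g$ is *tame at $x$* if its coefficients in some smooth chart around $x$ (a boundary chart in case (B)) are definable in $\mathcal S$;
* $g$ has *finite type at $x$* if $|\mathcal W(y)|\ge c\operatorname{dist}(x,y)^j$ for some $c>0$, some integer $j\ge0$, and all $y\in N$ near $x$.

Real-analytic metrics are tame, with $\mathcal S=\mathbb R_{\rm an}$. So are smooth metrics glued from finitely many analytic pieces using cutoffs built from $e^{-1/t}$, with $\mathcal S=\mathbb R_{\rm an,exp}$. The hypothesis of [A1] is finite type with $j=0$.

**Theorem 1.** *Let $n\ge3$, and let $(M,g)$ have positive type and not be conformally diffeomorphic to the round sphere or the Euclidean ball. Suppose that $g$ is real-analytic or, more generally, that at each point of $N$ it is tame or of finite type. Then, for every $\Lambda$:*

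1. *the solutions with $E(u)\le\Lambda$ form a compact subset of $C^\infty(M)$;*
2. *the solutions with $\operatorname{ind}(u)\le\Lambda$ form a compact subset of $C^\infty(M)$;*
3. *only finitely many numbers in $[0,\Lambda]$ are energies of solutions.*

Statements 1 and 3 are false for general smooth metrics when $n\ge25$, by [A2, B3, BM]. The next theorem shows that their failure has infinite codimension.

**Theorem 2.** *Let $n\ge6$ and let $T$ be a compact manifold of any dimension. For a residual set of smooth families $(g_t)_{t\in T}$, every $g_t$ has finite type at every point of $N$. Hence Theorem 1 applies to every member that has positive type and is not conformally the sphere or the ball.*

I do not prove compactness without a bound on the energy or the index. For analytic metrics, Theorem 1 reduces Schoen's question to an a priori volume bound, which remains open.

### The idea

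A bubble at $x$ with scale $\varepsilon$ has an energy deficit $G(x,\varepsilon)$. The Pohozaev method of [A1, G2, KMS] needs a sign for $\varepsilon\partial_\varepsilon G$, and this sign fails above the critical dimension. We use only $G>0$, which holds in every dimension.

Up to negligible errors, $G$ is definable. Bubble interactions are also positive and definable. A blow-up sequence therefore gives almost critical points of a positive definable function, with values tending to zero. A curve selection argument in the spirit of Łojasiewicz and Kurdyka [Ku] excludes this.

The variation produced by curve selection may move a cluster of bubbles much farther than its diameter. Proposition 8 provides a balancing law accurate enough for such variations.

The reduction follows Bahri [Ba], and the treatment of the weak limit follows Brendle [B1]. Łojasiewicz inequalities near bubbling configurations on Euclidean domains are studied in [JXZ].

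For $n\le5$ the whole solution set is compact by the results above. So in Sections 2–6 we assume $n\ge6$, and then $1<p\le2$.

## 2. Notation and quoted results

Put $m=\dim N$, $\lambda=n-2$, $a=\lambda/2$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. Then $m-\lambda\in\{1,2\}$ and $a(p+1)=m$.

### The Green operator

Define $K$ by $\langle Kf,v\rangle=\int_Nfv$. Its kernel on $M\times N$ is comparable to $\operatorname{dist}^{-\lambda}$, and is asymptotic to $k_0\operatorname{dist}^{-\lambda}$ at the diagonal. For a smooth family of metrics, all parameter derivatives of the kernel are $O(\operatorname{dist}^{-\lambda})$.

As an operator on $N$, $K$ is a classical pseudodifferential operator of order $\lambda-m$. It inverts the conformal Laplacian in case (C), and the associated Dirichlet-to-Robin operator in case (B). Its full symbol is computed from the jets of the metric by the usual recursions [LU; Ta, Ch. 7].

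### The model

Let $K_0$ have kernel $k_0|y-y'|^{-\lambda}$ on $\mathbb R^m$. Let $U=\kappa\langle y\rangle^{-\lambda}$ solve $U=K_0(U^p)$, extended harmonically to the half-space in case (B). Put
$$U_\varepsilon=\varepsilon^{-a}U(\cdot/\varepsilon),\qquad \kappa_1=\int_{\mathbb R^m}U^p=\kappa/k_0,\qquad Q(u)=\frac{\|u\|^2}{\|u\|_{L^{p+1}(N)}^2}.$$
Let $E_0$ and $Q_0$ be the Euclidean values of $E$ and $Q$ at $U$.

Set $J_0=aU+y\cdot\nabla U$ and $J_\alpha=\partial_\alpha U$ for $1\le\alpha\le m$. Stereographic projection diagonalizes the compact operator $v\mapsto pK_0(U^{p-1}v)$ by spherical harmonics. Its eigenvalue is $p$ on $U$ and $1$ on $\operatorname{span}\{J_\alpha\}$. All other eigenvalues are less than $1$.

Fix $\Psi_0,\dots,\Psi_m\in C_c^\infty(B_1)$ with
$$\int\Psi_\alpha U=0,\qquad\int\Psi_\alpha J_\beta=\delta_{\alpha\beta}.$$
We take $\Psi_0$ radial and, for $\alpha\ge1$, $\Psi_\alpha$ equal to $y_\alpha$ times one fixed radial function.

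Splitting the integral at $|y'|=|y|/2$ and $|y'|=2|y|$ gives
$$\int|y-y'|^{-\lambda}\langle y'\rangle^tU^p(y')\,dy'\le C\langle y\rangle^{(t-1/2)_+}U(y),\qquad0\le t<m.\tag{1}$$

**Lemma 3.** *Let $0<t<m$, and let $f$ be continuous and $O(\langle y\rangle^tU)$. There is a unique pair $v=O(\langle y\rangle^tU)$, $\sigma\in\operatorname{span}\{\Psi_\alpha\}$ with*
$$v-K_0(pU^{p-1}v+\sigma)=f,\qquad\int\Psi_\alpha v=0\quad\text{for all }\alpha.\tag{2}$$

*Proof.* By (1) and Arzelà–Ascoli, the system is Fredholm of index zero in the weighted sup norm. Suppose $f=0$. Iterating (1) gives $v=O(U)$. Multiplying by $pU^{p-1}J_\alpha$ and integrating gives $\int\sigma J_\alpha=0$, so $\sigma=0$. Then $v\in\operatorname{span}\{J_\alpha\}$, and the constraints give $v=0$. ∎

The same argument gives uniqueness in $\dot H^1$.

### Coordinates

Fix $x_*\in N$ and a chart around it, using the given chart if $g$ is tame at $x_*$. After a linear change, the metric of $N$ is Euclidean at $x_*$. Let $\Omega\subset N$ be a small coordinate ball around $x_*$. Bubble parameters are $P=(x,\varepsilon)\in\Omega\times(0,\varepsilon_0)$. We shrink $\Omega$ and $\varepsilon_0$ finitely many times without comment.

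For $x\in\Omega$ choose a metric $g_x=f_x^{4/(n-2)}g$ with $f_x(x)=1$, and $g_x$-normal coordinates $\psi_x$ at $x$ (Fermi coordinates in case (B)), such that
$$\det g_x=1+O(|z|^{2\lfloor a\rfloor+2}).$$
These exist by [LP, Thm. 5.1] and [M2, Prop. 3.1]. In particular, the volume density is $1+O(|z|^{\lambda+1})$. Let $H_k(x)$ be the degree-$k$ part of the Taylor series of the matrix $\log g_x$.

We choose frames by Gram–Schmidt, and take $\log f_x$ to be a cut-off polynomial. Its coefficients come from a finite algebraic recursion in the jets of $g$. Everything then depends smoothly on $x$. **If $g$ is tame at $x_*$, each function $x\mapsto H_k(x)$ is definable**, because derivatives of definable functions are definable.

Put $k_1=2$ in case (C) and $k_1=1$ in case (B). Then $H_k=0$ for $k<k_1$. The tensor $H_{k_1}(x)$ is a nonzero universal multiple of $W_{ikjl}z^kz^l$ in case (C), and of $\mathcal W_{ij}z_n$ in case (B).

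For a function $v$ on $M$ define
$$\hat v(y)=\varepsilon^a(v/f_x)(\psi_x(\varepsilon y)),\qquad\ell_{P,\alpha}(v)=\int_{\mathbb R^m}\Psi_\alpha\hat v=\int_N\Psi_{P,\alpha}v .$$
The last equality defines $\Psi_{P,\alpha}$.

Suppose that $\varepsilon\to0$ and $\hat v\rightharpoonup U$. Write nearby parameters as $P'=(\psi_x(\varepsilon\xi'),\varepsilon e^{\xi_0})$. Then
$$\ell_{P',\alpha}(v)\longrightarrow\int\Psi_\alpha(y)\,e^{a\xi_0}U(\xi'+e^{\xi_0}y)\,dy\quad\text{in }C^1_{\rm loc}\text{ as functions of }\xi .\tag{3}$$
The limit map vanishes at $\xi=0$, and its differential there is the identity.

### Test functions and mass

We use the following weakened form of the estimates of Brendle [B2, §3] in case (C), and of Almaraz [A4, §3], extending Chen [Ch], in case (B). Let $K_x$ be the Green kernel of $g_x$, and let $\chi_\delta$ be a cutoff equal to $1$ for $|z|\le\delta$ and to $0$ for $|z|\ge2\delta$.

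**Theorem A.** *For each small $\delta>0$ there are functions*
$$\bar u_P=f_x\big(\chi_\delta(U_\varepsilon+\phi)+(1-\chi_\delta)\kappa_1\varepsilon^aK_x(\cdot,x)\big),\qquad|\partial^j\phi|\le C_jU_\varepsilon\sum_{1\le k\le a}|H_k(x)|(\varepsilon+|z|)^{k-j},$$
*such that, as $\varepsilon\to0$ and uniformly in $x$,*
$$\begin{aligned}\|\bar u_P\|^2-Q_0\|\bar u_P\|^2_{L^{p+1}(N)}\le{}&-c\,\varepsilon^\lambda\sum_{k\le a}|H_k(x)|^2\int_\varepsilon^\delta r^{2k-\lambda-1}dr\\&-\varepsilon^\lambda\Big(\mathcal I(x,\delta)-C_\delta\sum_{k\le a}|H_k(x)|-C\delta^{1/2}-o(1)\Big).\end{aligned}$$
*Here $c,C>0$ are independent of $\delta$, and the flux integral $\mathcal I(x,\delta)$ is continuous in $x$.*

*If $H_k(x)=0$ for all $k\le a$, the metric $K_x(\cdot,x)^{4/(n-2)}g_x$ on $M\setminus\{x\}$ is asymptotically flat of order greater than $a$. In that case $\mathcal I(x,\delta)$ tends to a positive multiple of its mass as $\delta\to0$.*

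This metric is scalar-flat, with minimal boundary in case (B). By the positive mass theorem, its mass is positive unless $M$ is conformally the sphere or the ball. That theorem now holds in all dimensions; see Brendle–Wang [BW] and [KWW, Thm. 1.1]. The boundary version follows by doubling [ABL], as recorded in [G2].

## 3. One bubble

In Sections 3 and 4, $o(1)$ refers to $\varepsilon\to0$, uniformly in $x$, unless stated otherwise. Put
$$\omega_P(z)=\varepsilon^a(\varepsilon+\operatorname{dist}(x,z))^{-\lambda}.$$
The splitting used for (1) gives, for $L\ge1$,
$$K(\omega_P^p)\le C\omega_P,\qquad K\big(\omega_P^p\,1_{\{\operatorname{dist}(x,\cdot)\ge L\varepsilon\}}\big)\le CL^{-1}\omega_P.\tag{4}$$
Let $\zeta$ be a cutoff supported in the fixed chart and equal to $1$ near $\overline\Omega$.

**Proposition 4.** *There is a smooth family of positive functions $V_P$, and of sources $\sigma_P=\sum c_\alpha(P)\Psi_{P,\alpha}$, with*
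$$V_P=K(V_P^p+\sigma_P),\qquad\ell_P(V_P)=0.$$
*It has the following properties.*

*(i) $V_P\asymp\omega_P$, and $\hat V_P\to U$ locally uniformly. If $\operatorname{dist}(x,z)/\varepsilon\to\infty$, then $V_P(z)=(1+o(1))\kappa_1\varepsilon^aK(z,x)$.*

*(ii) Let $F$ be obtained from $V_P$ by any product of the operators $\varepsilon\partial_\varepsilon$ and $\partial_{x^\beta}+\zeta\partial_{z^\beta}$, $1\le\beta\le m$, written in the fixed chart. Then*
$$|\nabla^jF|\le C\omega_P\,(\varepsilon+\operatorname{dist}(x,\cdot))^{-j}.$$

*(iii) The functions $c_\alpha(P)$ and*
$$G(P):=E_0-E(V_P)$$
*are $o(1)$, together with all their derivatives in $(x,\log\varepsilon)$.*

*Proof.* Choose diffeomorphisms $\Theta_x$ of $M$, smooth in $x$, with $\Theta_x\circ\psi_{x_*}=\psi_x$ near $0$. By conformal covariance we may work with the metrics $\Theta_x^*g_x$. The centre and the coordinates are then fixed, and $x$ is only a parameter of the metric.

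Let $\tilde V=K(\chi U_\varepsilon^p)$, where $\chi$ is a fixed cutoff. All derivatives of $\tilde V$ in $(x,\log\varepsilon)$ are $O(\omega_P)$. By (4), only the source within distance $O(\varepsilon)$ of the centre contributes at leading order. Hence $\tilde V$ satisfies (i), and $K(\tilde V^p)=(1+o(1))\tilde V$ uniformly.

Consider the map
$$(v,c)\longmapsto\Big(v-\tilde V^{-1}K\big(\tilde V^pv^p+\textstyle\sum c_\alpha\Psi_{P,\alpha}\big),\ \ell_P(\tilde Vv)\Big)$$
near $(1,0)\in C^0(N)\times\mathbb R^{m+1}$. By (4), all its derivatives in $(x,\log\varepsilon,v,c)$ are uniformly bounded. Its value at $(1,0)$ is $o(1)$, and its differential there is Fredholm of index zero.

This differential is uniformly invertible. Otherwise, take $\varepsilon\to0$ and vectors with $\|v\|_\infty+|c|=1$ whose images tend to zero. After rescaling, a subsequence of $(\tilde Vv,c)$ converges locally uniformly to a solution of (2) with $f=0$. By Lemma 3 the limit is zero. The second estimate in (4) then gives $\|v\|_\infty\to0$, a contradiction.

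The implicit function theorem gives a zero $(v,c)=(1,0)+o(1)$ with all parameter derivatives bounded. Put $V_P=\tilde Vv$ on $N$, and extend it to $M$ by the equation. This gives (i), and bounds all parameter derivatives of $V_P$ by $C\omega_P$.

Apply interior and boundary elliptic estimates to the equation and to its parameter derivatives, on balls of radius $c(\varepsilon+\operatorname{dist}(x,\cdot))$. This bounds the spatial derivatives. Under $\Theta_x$, the operator $\partial_{x^\beta}+\zeta\partial_{z^\beta}$ becomes $\partial_{x^\beta}$ plus a smooth vector field vanishing at the centre. Thus (ii) holds.

Since $\int\sigma_PV_P=0$, we have
$$E(V_P)=\big(\tfrac12-\tfrac1{p+1}\big)\int_NV_P^{p+1}=\big(\tfrac12-\tfrac1{p+1}\big)Q(V_P)^{\frac{p+1}{p-1}}.\tag{5}$$
So $G$ and $c$ are $o(1)$, with all derivatives bounded. Interpolation gives (iii). ∎

By (i) and (ii), $V_P$ differs from a cut-off standard bubble by $o(1)$ in $H^1$.

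**Proposition 5.** *There are smooth functions $A_1,\dots,A_\lambda,A_*$ on $\Omega$ such that*
$$G(x,\varepsilon)=\sum_{k=1}^\lambda A_k(x)\varepsilon^k+A_*(x)\varepsilon^\lambda\log\varepsilon+\mathcal E,\qquad|\mathcal E|+|\partial_x\mathcal E|+|\varepsilon\partial_\varepsilon\mathcal E|\le C\varepsilon^{\lambda+1/4}.$$
*The functions $A_1,\dots,A_{\lambda-1},A_*$ are universal polynomials in the $H_j(x)$. Moreover $A_k=0$ for $k<2k_1$.*

*Proof.* Put $\tau=\lambda+\frac12$, so that $\tau<m$.

*Step 1: the kernel.* In the coordinates $\psi_x$, the symbol terms of $K_x$ of order greater than $-m$ give kernels homogeneous in $z-z'$. The term of order $-m$ gives a homogeneous kernel plus a logarithm. The remainder has a $C^{1/2}$ kernel. Taylor expansion in $z$ therefore gives
$$K_x(z,z')=\sum_{k=0}^\lambda K_k(z,z')+b\log|z-z'|+O\big(|z-z'|^{-\lambda}(|z|+|z'|)^\tau\big).$$
Here $K_k$ is homogeneous of degree $k-\lambda$, and
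$$|K_k|\le C|z-z'|^{-\lambda}(|z|+|z'|)^k.$$

Give $H_j$ weight $j$. By the symbol recursion and scaling, for $k<\lambda$ the kernel $K_k$ is a universal polynomial of weight $k$ in the $H_j$, with fixed kernels as coefficients. The number $b$ is also a polynomial in the $H_j$. Only $K_\lambda$ contains a nonlocal term, a constant depending smoothly on $x$.

Fix a small $r>0$. Set $\Omega_\varepsilon=\{|y|\le r/\varepsilon\}\subset\mathbb R^m$, $\theta(y)=\varepsilon\langle y\rangle$, and
$$\mathcal K_\varepsilon(y,y')=\sum_{k=0}^\lambda\varepsilon^kK_k(y,y')+\varepsilon^\lambda b\log(\varepsilon|y-y'|).$$
After rescaling, the source outside $\Omega_\varepsilon$ contributes $O(\varepsilon^m)$. By (1), the pair $v=\hat V_P$, $\sigma=\sum c_\alpha\Psi_\alpha$ satisfies
$$v=\int_{\Omega_\varepsilon}\mathcal K_\varepsilon(\cdot,y')(v^p+\sigma)(y')\,dy'+O(\theta^\tau U)\quad\text{on }\Omega_\varepsilon .\tag{6}$$

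*Step 2: a formal solution.* Insert
$$\tilde v=U+\sum_{k=1}^\lambda\varepsilon^kv_k+\varepsilon^\lambda\log\varepsilon\;v_*,\qquad\tilde\sigma=\sum_{k=1}^\lambda\varepsilon^k\sigma_k+\varepsilon^\lambda\log\varepsilon\;\sigma_*$$
into (6), integrate over all of $\mathbb R^m$, and compare coefficients.

Each pair $(v_k,\sigma_k)$ must solve (2). Its right side is a linear combination of terms
$$K_j(U^{p-l}v_{i_1}\cdots v_{i_l}),\qquad j+i_1+\dots+i_l=k,\quad 1\le i_1,\dots,i_l<k.$$
For $k=\lambda$ there is also the term
$$b\int\log|y-y'|\,U^p(y')\,dy'=b\kappa_1\log\langle y\rangle+O(1).$$
The right side for $v_*$ is the constant $b\kappa_1$.

Lemma 3 solves these equations successively, with $t=k$ for $k<\lambda$, $t=\lambda$ for $v_*$, and $t=\lambda+\frac14$ for $v_\lambda$. Using (1) again,
$$v_k=O(\langle y\rangle^kU)\ \ (k<\lambda),\qquad v_*=b\kappa_1+O(\langle y\rangle^{-1/2}),\qquad v_\lambda=b\kappa_1\log\langle y\rangle+O(1).$$
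Hence the part of $\tilde v$ of order $\lambda$ is $O(\theta^\lambda(1+|\log\theta|)U)$. For $r$ small it follows that $|\tilde v-U|\le C\theta U\le U/2$ on $\Omega_\varepsilon$.

Expand $\tilde v^p$ by Taylor's formula. Every omitted integrand on $\Omega_\varepsilon$ is bounded by
$$C|y-y'|^{-\lambda}(\theta(y)+\theta(y'))^\tau U^p(y').$$
The retained integrands, grouped by order, obey the same bound for $y'\notin\Omega_\varepsilon$, where $\theta(y')\ge r$. By (1), the pair $(\tilde v,\tilde\sigma)$ also satisfies (6).

*Step 3: the remainder.* The differences $w=\hat V_P-\tilde v$ and $\sigma'=\sigma-\tilde\sigma$ satisfy $\int\Psi_\alpha w=0$ and
$$w=\int_{\Omega_\varepsilon}\mathcal K_\varepsilon\,(q_\varepsilon w+\sigma')+O(\varepsilon^\tau\langle y\rangle^{1/2}).$$
Here $|\mathcal K_\varepsilon|\le CK_0$, $0\le q_\varepsilon\le CU^{p-1}$, and $q_\varepsilon\to pU^{p-1}$ locally uniformly. We claim that
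$$\sup_{\Omega_\varepsilon}\langle y\rangle^{-1/2}|w|+|\sigma'|\le C\varepsilon^\tau.$$

If not, divide by the left side along a sequence on which its ratio to $\varepsilon^\tau$ tends to infinity. By (1) with $t=\tau$, the integral term is then uniformly bounded. So $\langle y\rangle^{-1/2}|w|\le C\langle y\rangle^{-1/2}+o(1)$, and the normalization cannot be lost at infinity. A subsequence converges locally uniformly to a nonzero solution of (2) with $f=0$. This contradicts Lemma 3.

*Step 4: the energy.* We have $\int\theta^\tau U^{p+1}=O(\varepsilon^\tau)$ because $\tau<m$. Therefore
$$\int_NV_P^{p+1}=\int_{\Omega_\varepsilon}\tilde v^{p+1}+O(\varepsilon^\tau).$$
Expand the integrand through order $\lambda$ and extend the integrals to $\mathbb R^m$. By (5), this gives the stated expansion with $\mathcal E=O(\varepsilon^\tau)$, and with the stated dependence of the coefficients. All derivatives of $\mathcal E$ in $(x,\log\varepsilon)$ are bounded. Interpolating with a derivative of high order gives the bound on the first derivatives.

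Finally, the construction is $O(m)$-equivariant. For $k<2k_1$, the weight-$k$ polynomial $A_k$ is thus an invariant linear function of $H_k$. No nonzero invariant linear function of $\mathcal W$ exists, since $\mathcal W$ is totally trace-free. In case (C), $H_3$ changes sign under $z\mapsto-z$. So these $A_k$ vanish. ∎

## 4. The deficit is positive and almost definable

Put
$$\mathcal A(P)=\varepsilon^\lambda\Big(1+\sum_{k\le a}|H_k(x)|^2\int_\varepsilon^1r^{2k-\lambda-1}dr\Big).$$

**Proposition 6.** *If $M$ is not conformally the sphere or the ball, then $G\ge c\mathcal A$ for $P$ near $(x_*,0)$.*

*Proof.* *Step 1: the test functions satisfy $Q(\bar u_P)\le Q_0-c\mathcal A(P)$.*

Suppose $H_k(x_*)\ne0$ for some $k\le a$. The corresponding integral in Theorem A diverges as $\varepsilon\to0$, so it dominates the error terms for any fixed $\delta$.

Otherwise the mass at $x_*$ is positive. Fix $\delta$ with $\mathcal I(x_*,\delta)>2C\delta^{1/2}$, and use the continuity of $\mathcal I$ and $H_k$ in $x$.

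*Step 2: $V_P$ is a constrained local minimum.* We claim that $Q(v)\ge Q(V_P)$ if $\ell_P(v)=0$ and both $\varepsilon$ and $\|v-V_P\|$ are small.

Multiply $v$ by a constant so that $w=v-V_P$ satisfies $\int V_P^pw=0$. Then $\langle V_P,w\rangle=0$, and
$$\frac{Q(v)}{Q(V_P)}=1+\|V_P\|^{-2}\Big(\|w\|^2-p\int_NV_P^{p-1}w^2+O(\|w\|^{p+1})\Big).$$
The quadratic form is uniformly coercive on such $w$. Otherwise a normalized sequence would have a rescaled weak limit $\bar w$ with
$$\int|\nabla\bar w|^2\le1\le p\int U^{p-1}\bar w^2,\qquad\int U^p\bar w=\int\Psi_\alpha\bar w=0.$$
This contradicts the spectral description in Section 2, and proves the claim.

*Step 3: comparison.* Give the parameter space the hyperbolic metric $\varepsilon^{-2}(dx^2+d\varepsilon^2)$. By Proposition 4(iii), the gradient and Hessian of $G$ in this metric are $o(1)$.

The bound on $\phi$ in Theorem A gives
$$\|\bar u_P-V_P\|=o(1),\qquad|\ell_P(\bar u_P)|\le C\sum_{k\le a}|H_k|\varepsilon^k\le C\mathcal A^{1/2}.$$
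By (3), there is $P'$ within hyperbolic distance $C\mathcal A(P)^{1/2}$ of $P$ with $\ell_{P'}(\bar u_P)=0$. Steps 1 and 2, with (5), give $G(P')\ge c\mathcal A(P)$. Taylor's formula and Young's inequality now yield
$$G+C_1|\nabla G|^2\ge c_1\mathcal A>0\tag{7}$$
at all $P$ near $(x_*,0)$.

*Step 4: removing the gradient.* Let $P''=\exp_P(-4C_1\nabla G(P))$. Since the Hessian is $o(1)$,
$$G(P'')=G(P)-(4C_1+o(1))|\nabla G(P)|^2,\qquad|\nabla G(P'')|=(1+o(1))|\nabla G(P)|.$$
Inequality (7) at $P''$ gives $G(P)\ge2C_1|\nabla G(P)|^2$. Inequality (7) at $P$ then gives $G\ge\frac23c_1\mathcal A$. ∎

Replace $\mathcal S$ by its Pfaffian closure. This structure is o-minimal and defines the logarithm [Sp].

**Corollary 7.** *Suppose in addition that $g$ is tame or of finite type at $x_*$. There is a smooth definable function $G^*$ such that, as $P\to(x_*,0)$,*
$$|G-G^*|+|\varepsilon\partial_\varepsilon(G-G^*)|=o(G),\qquad|\partial_x(G-G^*)|=O(G).$$
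*Also $G^*$, $\partial_xG^*$ and $\varepsilon\partial_\varepsilon G^*$ are $O(\varepsilon)$.*

*Proof.* In the expansion of Proposition 5, delete $\mathcal E$ and replace $A_\lambda(x)$ by $A_\lambda(x_*)$. These changes satisfy the required bounds because $G\ge c\varepsilon^\lambda$. In the tame case the result is definable.

In the finite type case, Proposition 6 and the inequality $2k_1\le\lambda$ give
$$G\ge c\,|x-x_*|^{2j}\big(\varepsilon^{2k_1}+\varepsilon^\lambda|\log\varepsilon|\big).$$
Recall that $A_k=0$ for $k<2k_1$. We may therefore also replace $A_{2k_1},\dots,A_{\lambda-1},A_*$ by their Taylor polynomials of degree $2j+1$ at $x_*$. ∎

## 5. Several bubbles

Let $u=u_\nu$ be a sequence of solutions with bounded energy. We omit $\nu$ and pass to subsequences freely. From now on $o(1)$ refers to $\nu\to\infty$, and unmarked integrals are over $N$.

### Decomposition

We use Struwe's theorem [St; B1, §4], and its boundary version [A3]. There are a function $u_\infty$, either zero or a solution, an integer $k\ge0$, and parameters $P_i=(x_i,\varepsilon_i)$ with $x_i\to x_i^*\in N$ and $\varepsilon_i\to0$, such that
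$$\Big\|u-u_\infty-\sum_{i=1}^kV_{P_i}\Big\|\to0,\qquad\frac{\varepsilon_i\varepsilon_j}{\varepsilon_i^2+\varepsilon_j^2+\operatorname{dist}(x_i,x_j)^2}\to0\quad(i\ne j).$$
We use one chart for each distinct limit point, and take these charts disjoint. Assume $k\ge1$. Write $V_i,\sigma_i,\Psi_{i,\alpha},c_{i,\alpha}$ for the objects attached to $P_i$.

If $u_\infty>0$, we add an index $0$. Let $\{\Psi_{0,\alpha}\}$ be an $L^2(N)$-orthonormal basis of the kernel of the linearized equation at $u_\infty$. For small $\eta$, the implicit function theorem gives a unique $V_0=V_0(\eta)$ near $u_\infty$, and a small $\sigma_0=\sum c_{0,\alpha}\Psi_{0,\alpha}$, with
$$V_0=K(V_0^p+\sigma_0),\qquad\int\Psi_{0,\alpha}(V_0-u_\infty)=\eta_\alpha.\tag{8}$$
If $u_\infty=0$, the index $0$ is omitted. For all indices we have $|\Psi_{i,\alpha}|\le CV_i^p$ on $N$.

Put $S=\sum V_i$ and $w=u-S$. We can choose $\eta=o(1)$, and move each $P_i$ by hyperbolic distance $o(1)$, so that
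$$\int\Psi_{i,\alpha}w=0\quad\text{for all }i,\alpha,\qquad\|w\|\to0.\tag{9}$$
Indeed, as functions of the rescaled parameters, these integrals converge uniformly to the maps (3) for $i\ge1$, and to $-\eta_\alpha$ for $i=0$. The limit has a nondegenerate zero at the origin, so the Brouwer degree applies.

Order the bubbles so that $\varepsilon_1\ge\dots\ge\varepsilon_k$, and set $\varepsilon_0=1$. For $i<j$ define
$$I_{ij}=\Big(\frac{\varepsilon_i\varepsilon_j}{d_{ij}^2}\Big)^a,\qquad d_{ij}^2=\begin{cases}\varepsilon_i^2+\varepsilon_j^2+|x_i-x_j|^2&\text{if }i\ge1\text{ and }x_i^*=x_j^*,\\1&\text{otherwise.}\end{cases}$$
Let $I=\sum_{i<j}I_{ij}$. Then $I\to0$ and $\varepsilon_j/d_{ij}\to0$.

Proposition 4(i) gives the usual interaction estimates [Ba]. For $i<j$,
$$\int V_j^pV_i=(\gamma_{ij}+o(1))I_{ij},\qquad\int V_i^pV_j\le CI_{ij},\qquad\int(V_iV_j)^{\frac{p+1}2}\le CI_{ij}^{\frac{p+1}2}|\log I_{ij}|.\tag{10}$$
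The constants $\gamma_{ij}$ are positive. They equal $\kappa\kappa_1$ for equal limit points, $\kappa_1^2K(x_i^*,x_j^*)$ for distinct limit points, and $\kappa_1u_\infty(x_j^*)$ for $i=0$.

To check the first estimate, fix a small $\delta$. The ball $B(x_j,\delta d_{ij})$ contributes $(1+O(\delta)+o(1))\kappa_1\varepsilon_j^aV_i(x_j)$. Its complement contributes at most $C_\delta I_{ij}\varepsilon_j/d_{ij}$. The second estimate follows from the first, the symmetry of $\langle V_i,V_j\rangle$, and $c_{i,\alpha}\to0$. The third is a direct integration.

Define
$$R=\sum V_i^p-S^p,\qquad\Upsilon=\frac{S^{p+1}-\sum V_i^{p+1}}{p+1}-\sum_{i\ne j}V_i^pV_j .$$
Regard these as functions of the numbers $V_i$, with partial derivatives $\partial_i$. Expanding around the largest $V_i$ and using $1<p\le2$ gives
$$\begin{gathered}\sum V_i|\partial_iR|=p|R|\le C\sum_{i<j}(V_iV_j)^{p/2},\\|\Upsilon|+\sum V_i|\partial_i\Upsilon|\le C\sum_{i<j}(V_iV_j)^{\frac{p+1}2}.\end{gathered}\tag{11}$$
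With $q=(p+1)/p$, it follows from (10) that $\|R\|_{L^q}^2=o(I)$. When there is only one profile, $I=0$ and $o(I)$ means zero.

### The remainder

Put $\rho=R+\sum\sigma_i$. For all $v\in H^1(M)$,
$$\langle S,v\rangle=\int(S^p+\rho)v,\qquad\langle w,v\rangle=\int(u^p-S^p-\rho)v.\tag{12}$$
We claim that
$$\|w\|+\sum|c_{i,\alpha}|\le C\|R\|_{L^q}.\tag{13}$$

We have the pointwise bound
$$\Big|u^p-S^p-p\sum V_i^{p-1}w\Big|\le C\Big(|w|^{p-1}+\sum_{i<j}(V_iV_j)^{\frac{p-1}2}\Big)|w|,$$
and the right side is $o(\|w\|)$ in $L^q$. If (13) fails, divide $(w,c)$ by its left side. The normalized quantities satisfy
$$w=K\Big(p\sum V_i^{p-1}w-\sum\sigma_i\Big)+o(1)\quad\text{in }H^1.$$

Rescale at $P_i$ and take weak limits. The terms with $j\ne i$ disappear by (10) and Hölder's inequality. By (9), the limit solves (2) with $f=0$, so it vanishes. For $i=0$ the same conclusion holds without rescaling, by the choice of $\Psi_{0,\alpha}$.

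Thus the normalized $c$ tends to zero, and Rellich's theorem gives $\int V_i^{p-1}w^2\to0$ for every $i$. Testing with $w$ gives $\|w\|\to0$. This contradicts the normalization and proves (13).

### The balancing law

Call a sequence of parameter variations $Z=(\dot x_i,\dot\varepsilon_i)_{i=1}^k$ *admissible* if there are smooth vector fields $X=X_\nu$ on $M$ such that
$$\|X\|_{C^1}\le C,\qquad|\dot\varepsilon_i|+|\dot x_i-X(x_i)|\le C\varepsilon_i,\qquad\dot x_i\to0.$$
We require $X$ to be tangent to $N$, and supported where the cutoffs $\zeta$ equal $1$. The speed $|\dot x_i|$ may be much larger than $\varepsilon_i$ and $d_{ij}$.

**Proposition 8.** *For every admissible $Z$,*
$$Z\Big(\sum_{i=1}^kG(P_i)+\sum_{i<j}\gamma_{ij}I_{ij}\Big)=o(I).$$

*Proof.* Let $P_i(t)=P_i+t(\dot x_i,\dot\varepsilon_i)$, and keep $V_0$ fixed. A dot denotes $\partial_t$ at $t=0$. Put $D=\partial_t+X$, and let $\operatorname{div}$ be the divergence on $N$. Then
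$$\frac d{dt}\int F=\int(DF+F\operatorname{div}X).$$

The field $X-\zeta\,\dot x_i\cdot\partial_z$ is $O(\varepsilon_i+\operatorname{dist}(x_i,\cdot))$. Proposition 4, the definition of $\Psi_{i,\alpha}$, and (11) therefore give
$$|DV_i|\le CV_i,\qquad|D\Psi_{i,\alpha}|\le CV_i^p,\qquad|DR|\le C|R|,\qquad|c_{i,\alpha}|+|\dot c_{i,\alpha}|=o(1).\tag{14}$$

*Step 1: $\frac d{dt}E(S)=o(I)$.* Set
$$\mathcal N=u^p-S^p-pS^{p-1}w,\qquad\Gamma=\frac{u^{p+1}-S^{p+1}}{p+1}-S^pw.$$
Since $p\le2$,
$$|\mathcal N|\le CS^{p-2}w^2,\qquad|\Gamma|\le C(S^{p-1}w^2+|w|^{p+1}).$$

Differentiate the first equation in (12) with $v$ fixed, and then take $v=w$. Take $v=\dot S$ in the second equation. Together these give
$$\frac d{dt}E(S)=\int\rho\dot S=-\int\dot\rho\,w+\int\mathcal N\dot S .$$
Next take $v=Xw$ in the second equation. Using $X\Gamma=(u^p-S^p)Xw+\mathcal N\,XS$ and integrating by parts,
$$0=\langle w,Xw\rangle+\int\mathcal N\,XS+\int\Gamma\operatorname{div}X-\int(X\rho+\rho\operatorname{div}X)w .$$
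Adding the two identities gives
$$\frac d{dt}E(S)=\langle w,Xw\rangle+\int\mathcal N\,DS+\int\Gamma\operatorname{div}X-\int(D\rho+\rho\operatorname{div}X)w.\tag{15}$$

Since $X$ is tangent to $\partial M$, integration by parts gives $|\langle w,Xw\rangle|\le C\|X\|_{C^1}\|w\|^2$. The next two terms are $O(\|w\|^2)$, by (14) and the Sobolev inequality.

In the last term, the contributions $\dot c_{i,\alpha}\int\Psi_{i,\alpha}w$ vanish by (9). The rest is $O\big((\|R\|_{L^q}+|c|)\|w\|\big)$. By (13), the right side of (15) is $O(\|R\|_{L^q}^2)=o(I)$.

*Step 2: differentiating the energy directly.* Since $\langle V_i,V_j\rangle=\int(V_i^p+\sigma_i)V_j$,
$$E(S)=\sum E(V_i)-\sum_{i<j}\int V_j^pV_i+\sum_{i<j}\int\sigma_iV_j-\int\Upsilon .$$
By (10), (11) and (14), the last two terms have derivative $o(I)$. The first term has derivative $-Z\sum G(P_i)$. It remains to differentiate the first estimate in (10).

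For $|t|\le t_0$, with $t_0$ small and fixed, let $\Xi_t(z)=z+tX(z)$ in the charts, and $\Xi_t(z)=z$ elsewhere. These are diffeomorphisms whose Jacobians have bounded $t$-derivatives. Admissibility gives $\omega_{P_i(t)}\circ\Xi_t\asymp\omega_{P_i}$.

By Proposition 4(ii), the first two $t$-derivatives of $V_i(t)\circ\Xi_t$ are $O(V_i)$. This also holds for $i=0$. Changing variables by $\Xi_t$, we see that $\int V_j(t)^pV_i(t)$ has second derivative $O(I_{ij})$. The same bound holds for $I_{ij}(t)$, because $|\dot x_i-\dot x_j|\le Cd_{ij}$ when the limit points agree.

The function
$$t\longmapsto I_{ij}(0)^{-1}\Big(\int V_j(t)^pV_i(t)-\gamma_{ij}I_{ij}(t)\Big)$$
thus has bounded second derivative on $[-t_0,t_0]$. It tends to zero uniformly by (10), since $\dot x_i\to0$ leaves the limit points unchanged. Its derivative at $0$ therefore tends to zero. Combining this with Step 1 proves the proposition. ∎

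## 6. Proof of Theorem 1(1)

**Lemma 9.** *Let $\Phi>0$ be a definable $C^1$ function on a bounded definable open subset of a Euclidean space. Fix finitely many linear functions $l_s$, an integer $L\ge1$, and $\delta>0$. At every point $P$ where $\Phi(P)$ is sufficiently small, there is a vector $Z$ with*
$$d\Phi_P(Z)=\Phi(P),\qquad|Z|\le\delta,\qquad|l_s(Z)|\le(2L+1)\big(|l_s(P)|+\Phi(P)^L\big)\quad\text{for all }s.$$

*Proof.* The points admitting no such $Z$ form a definable set. Suppose $\Phi$ takes arbitrarily small values on it. By o-minimality and definable choice, the set contains a definable curve $P(t)$ with $\Phi(P(t))=t$. This curve is $C^1$ for small $t>0$.

Put $Z=tP'(t)$. Then $d\Phi(Z)=t=\Phi$.

Every definable function of $t$ has a limit in $[-\infty,\infty]$ as $t\to0$. If $f$ is bounded and definable, the limit of $tf'$ is $0$, since otherwise $f$ would be unbounded. Hence $Z\to0$.

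For small $t$, each $l_s(P(t))$ has constant sign or vanishes identically. Apply l'Hôpital's rule to $f=|l_s(P(t))|+t^L$:
$$\lim_{t\to0}\frac{tf'}f=\lim_{t\to0}\frac{\log f}{\log t}\in[0,L].$$
So $|l_s(Z)|\le|tf'|+Lt^L\le(2L+1)f$ for small $t$. Thus $Z$ has all the required properties, a contradiction. ∎

Let $u_\nu$ be solutions with bounded energy, decomposed as in Section 5.

If $k=0$, then $u_\nu\to u_\infty$ in $H^1$, and $u_\infty\ne0$ by the Sobolev inequality. Since $u_\nu^{p+1}$ is uniformly integrable on $N$, the standard regularity argument [LP, Che] gives convergence in $C^\infty$.

Suppose $k\ge1$. Using Corollary 7 in each chart, define
$$\Phi=\sum_{i=1}^kG^*(P_i)+\sum_{i<j}\gamma_{ij}I_{ij}.$$
This is a definable function of the parameters. Along our sequence all its terms are positive and $\Phi\to0$. In particular, $I\le C\Phi$ and $G(P_i)\le C\Phi$. Proposition 8 and Corollary 7, together with $\dot x_i\to0$, give
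$$Z\Phi=o(\Phi)\quad\text{for every admissible }Z.\tag{16}$$

*Step 1: very small bubbles are negligible.* After passing to a subsequence, there are integers $0\le l\le k$ and $L\ge1$ such that:

* $\varepsilon_i\ge\Phi^L$ for $i\le l$;
* $\varepsilon_i=O(\Phi^{L'})$ for every $L'$ when $i>l$.

Write $\Phi=\Phi_1+\Phi_2+\Phi_3$. Here $\Phi_1$ contains the terms involving only indices at most $l$, and $\Phi_2$ contains the interactions with $l<i<j$.

The part $\Phi_3$ consists of $G^*(P_j)=O(\varepsilon_j)$ for $j>l$, and of multiples of $I_{ij}\le(\varepsilon_j/\varepsilon_i)^a$ for $i\le l<j$. For admissible $Z$ we have $|ZG^*(P_j)|\le C\varepsilon_j$ and $|ZI_{ij}|\le CI_{ij}$. Hence
$$\Phi_3+|Z\Phi_3|=o(\Phi),\qquad|Z\Phi_2|\le C\Phi_2.$$

Following Bahri [Ba], take the weighted dilation $Z=\sum_{i>l}i\,\varepsilon_i\partial_{\varepsilon_i}$. It is admissible with $X=0$, and $Z\Phi_1=0$. For $l<i<j$,
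$$Z\log I_{ij}\ge a\big(j-i-2j\,\varepsilon_j^2/d_{ij}^2\big)\ge a/2 .$$
So (16) gives $\Phi_2=o(\Phi)$. Consequently $l\ge1$, $\Phi_1=(1+o(1))\Phi$, and
$$Z\Phi_1=o(\Phi_1)\quad\text{for every admissible }Z.\tag{17}$$

*Step 2: an admissible variation violating (17).* Apply Lemma 9 to $\Phi_1$, as a function of $P_1,\dots,P_l$, on the set where it is positive. As linear functions take the $\varepsilon_i$, and the components of $x_i-x_j$ for pairs in the same chart.

Letting $\delta\to0$ slowly along the sequence, we obtain vectors $(\dot x_i,\dot\varepsilon_i)_{i\le l}$ with
$$Z\Phi_1=\Phi_1,\qquad\dot x_i\to0,\qquad|\dot\varepsilon_i|\le C\varepsilon_i,\qquad|\dot x_i-\dot x_j|\le C(|x_i-x_j|+\varepsilon_l).$$
Here we used $\Phi_1^L\le\Phi^L\le\varepsilon_l$.

In each chart containing some $x_i$ with $i\le l$, define
$$X^\beta(z)=\min_i\big(\dot x_i^\beta+C|z-x_i|\big),\qquad1\le\beta\le m,$$
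with the minimum over those indices. This field is uniformly Lipschitz, and $|X(x_i)-\dot x_i|\le C'\varepsilon_l$ for $i\le l$.

Mollify $X$ at scale $\varepsilon_l$. In case (B), extend it independently of the normal coordinate. Multiply it by a fixed cutoff equal to $1$ near the limit point, and set $X=0$ elsewhere.

For $j>l$ put $\dot\varepsilon_j=0$ and $\dot x_j=X(x_j)$, which tends to zero. The resulting $Z$ is admissible and satisfies $Z\Phi_1=\Phi_1>0$. This contradicts (17). Hence $k=0$, and Theorem 1(1) is proved. ∎

## 7. Index, critical values, and generic families

**Proof of Theorem 1(2).** We bound the energy by the index, using the method of Korevaar [Ko]. Let $u$ be a solution, let $\mu=u^{p+1}d\mathrm{vol}_N$, and put $k=\operatorname{ind}(u)+1$.

The measure $\mu$ on $M$ is finite and non-atomic. The decomposition theorem of [GNY] gives $k$ annuli
$$\{r_i\le\operatorname{dist}(\cdot,z_i)<R_i\},$$
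each of measure at least $c\mu(M)/k$, whose doubles $\{r_i/2\le\operatorname{dist}(\cdot,z_i)<2R_i\}$ are disjoint. The constant $c>0$ depends only on $(M,g)$.

Take cutoffs $\eta_i$ equal to $1$ on the annuli and supported in their doubles, with $\int_M|d\eta_i|^n\le C$. Testing the equation with $u\eta_i^2$ gives
$$E''(u)[u\eta_i,u\eta_i]=\int_Mu^2|d\eta_i|^2-(p-1)\int\eta_i^2\,d\mu\le C\|u\|^2_{L^{2n/(n-2)}(M)}-c\,\frac{\mu(M)}k .$$
The functions $u\eta_i$ have disjoint supports, so at least one of these $k$ numbers is nonnegative.

We also have $\|u\|_{L^{2n/(n-2)}(M)}\le C\|u\|_{L^{p+1}(N)}$. This is trivial in case (C). In case (B) it is the harmonic extension inequality [HWY], applied in a fixed scalar-flat conformal metric.

It follows that $\mu(M)\le Ck^{(p+1)/(p-1)}$. The index is lower semicontinuous, so part 2 follows from part 1. ∎

**Proof of Theorem 1(3).** Let $u_\infty$ be a solution. The map $v\mapsto v^p$ is real-analytic on the positive functions in $C^0(N)$. So the family (8) and the function $\eta\mapsto E(V_0(\eta))$ are real-analytic.

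Every solution near $u_\infty$ belongs to this family, and corresponds to a critical point of this function. By the Łojasiewicz gradient inequality, all nearby solutions have the same energy. By part 1, finitely many such neighbourhoods cover the solutions with $E\le\Lambda$. ∎

**Proof of Theorem 2.** Let $\mathcal O$ be the ring of smooth germs at $0\in\mathbb R^m$, with maximal ideal $\mathfrak m$. Let $\Sigma_r$ be the set of $r$-jets of maps $F:\mathbb R^m\to\mathbb R^m$ with
$$\dim\mathcal O/\big((F)+\mathfrak m^{r+1}\big)>r.$$
By Tougeron's theorem [To, Ch. VII], $\Sigma_r$ is algebraic and its codimension tends to infinity with $r$. Fix $r$ with $\operatorname{codim}\Sigma_r>m+\dim T$.

If the jet of $F$ is not in $\Sigma_r$, Nakayama's lemma gives $\mathfrak m^r\subset(F)$. Then $|F(z)|\ge c|z|^r$ near $0$.

Take an $(r+2)$-jet of a metric at a point of $N$, in coordinates orthonormal at that point. Let $F$ consist of $m$ of the following components:

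* in case (B), $\mathcal W_{ij}$ with $1\le i<j\le n-1$;
* in case (C), $W_{1i1j}$ with $2\le i<j\le n$.

There are enough components because $n\ge6$. We claim that the map from metric jets to the $r$-jet of $F$ is a submersion near the given jet.

Vary $g_{ij}$ by $z_n\varphi_{ij}(z_1,\dots,z_{n-1})$ in case (B), and by $\varphi_{ij}(z)$ in case (C). Here $\varphi_{ij}$ is a homogeneous polynomial, of degree at least two in case (C). The linearization is triangular with respect to degree. Up to sign, its diagonal blocks are $\varphi\mapsto\frac12\varphi$ in case (B), and
$$\varphi\longmapsto\tfrac{n-3}{2(n-2)}\,\partial_1^2\varphi+(\text{second derivatives of }\varphi\text{ in }z_2,\dots,z_n)$$
in case (C). Both are surjective, the second by recursion on the powers of $z_1$. This proves the claim.

The preimage of $\Sigma_r$ is therefore locally a finite union of submanifolds of codimension greater than $\dim(N\times T)$. Cover the jet bundle by countably many such neighbourhoods. By Thom's transversality theorem, a residual set of families avoids all these submanifolds. For such a family, every $g_t$ has finite type at every point of $N$. ∎
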